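\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\title[Smooth fillings]{Smooth fillings of degenerations of minimal and Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Friedman's smooth filling problem, for projective fillings, for log canonical degenerations of minimal threefolds with smooth total space. Both a base change and a change of birational model are allowed, and the singularities of the special fibre need not be isolated. For Calabi--Yau threefolds the answer is local: a filling exists exactly when the special fibre is, near each singular point, the product of a Du Val singularity and a disc. The main step is a converse, for functions of four variables, to Brieskorn's theorem on simultaneous resolution.
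\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth complex algebraic curve, $0\in C$ a point and $t$ a local parameter at $0$. Let $\cX\to C$ be a flat projective morphism with connected fibres, smooth away from $0$, with special fibre $X_0$.

\begin{definition}\label{def:main}
We call $\cX/C$ a \emph{regular minimal degeneration} if $\cX$ is smooth, $K_\cX$ is nef over $C$ and the pair $(\cX,X_0)$ is log canonical. A \emph{birational smooth filling} consists of a finite base change $(C',0)\to(C,0)$ and a smooth projective morphism $\cY\to C'$, with $K_\cY$ nef over $C'$, such that $\cY$ is birational over $C'$ to $\cX'=\cX\times_CC'$. It is a \emph{simultaneous resolution} if the birational map is a morphism $\cY\to\cX'$ which is an isomorphism away from the special fibres.
\end{definition}

The smooth filling problem, which goes back to Friedman \cite{Fri83,Fri86}, asks which degenerations can be filled in smoothly. It is the geometric form of the problem of potentially good reduction. Finiteness of the monodromy is necessary. For abelian varieties and K3 surfaces it is also sufficient, and the same holds for hyper-K\"ahler manifolds \cite{KLSV18}, provided that the total space of the filling is allowed to be non-projective. For Calabi--Yau threefolds it is not sufficient, and some other criterion is needed.

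There is one classical source of fillings. Say that $\cX/C$ has \emph{Du Val type} at a singular point of $X_0$ if there are analytic coordinates $x_1,x_2,x_3,z_1,\ldots,z_{n-2}$ on $\cX$ at that point in which
\[ t=g(x_1,x_2,x_3), \]
where $g$ is the standard equation of a singularity of type $A$, $D$ or $E$. We say that $\cX/C$ has Du Val type if this holds at every singular point of $X_0$. Near such a point Brieskorn \cite{Bri68} constructs simultaneous resolutions. The second homology of the Milnor fibre is a root lattice, and we call the images of its roots in $H_2(X_t,\Z)$ the \emph{vanishing roots}. Our main result is that, for threefolds, every filling is accounted for by this construction.

\begin{theorem}[Theorems \ref{thm:minimal} and \ref{thm:cy}]\label{thm:intro}
Let $\cX/C$ be a regular minimal degeneration of threefolds.
\begin{enumerate}
\item It has a birational smooth filling if and only if it has Du Val type and some line bundle on the geometric generic fibre has non-zero degree on every vanishing root. In that case it has a simultaneous resolution.
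\item Suppose that the general fibre is a Calabi--Yau threefold. Then $\cX/C$ has a birational smooth filling if and only if it has Du Val type. In that case the singular locus of $X_0$ is a disjoint union of smooth elliptic curves.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item If the local monodromy acts trivially on the N\'eron--Severi group of the geometric generic fibre, for instance if that group has rank one, then a filling exists only when $X_0$ is already smooth (Corollary \ref{cor:ns}).
\item Singular Calabi--Yau degenerations of Du Val type exist, and the condition on line bundles in the first part cannot be omitted (Examples \ref{ex:schoen} and \ref{ex:product}).
\end{enumerate}
\end{remark}

Earlier work has provided obstructions for particular kinds of singularity. Voisin \cite{Voi90} and Lunardon and Nicaise \cite{LN24} treat ordinary double points. Wang \cite{Wan97} treats threefolds with terminal Gorenstein singularities, without allowing the birational model to change. Cynk and van Straten \cite{CvS22} give an unfillable Calabi--Yau degeneration with finite monodromy and non-isolated singularities. Most recently, Eriksson and Freixas i Montplet \cite{EF26} have used the BCOV invariant to exclude birational smooth fillings of Calabi--Yau degenerations with isolated $ADE$ or terminal Brieskorn--Pham singularities, as well as of two examples with non-isolated singularities. Their Conjecture A predicts the same for all isolated terminal singularities. In dimension three, Theorem \ref{thm:intro} replaces these obstructions by a necessary and sufficient condition. On the positive side, the special role of elliptic curves of Du Val singularities on Calabi--Yau threefolds was discovered by Wilson \cite{Wil92}, and the associated Weyl group actions were studied by Szendr\H{o}i \cite{Sze04}.

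The proof has three parts. We first turn an arbitrary filling into a simultaneous resolution by a sequence of fourfold flops, using Koll\'ar's involution \cite{Kol89} to see that each flop keeps the family smooth. We then classify the singularities which admit a simultaneous resolution. The observation here is that a contracted curve of arithmetic genus zero must move in the total space, but cannot leave the special fibre. We apply this to smooth curves, to pairs of curves and to double curves, and we combine it with A'Campo's theorem on the trace of the monodromy. Finally, in the Calabi--Yau case, the leading term of the periods of the volume form supplies the line bundle needed to glue Brieskorn's local resolutions.

We only consider projective fillings of algebraic families, and we say nothing about the sign of the BCOV coefficient, which is also part of the conjecture in \cite{EF26}. In higher dimensions our result is partial: we describe the singularities which admit a simultaneous resolution outside codimension four (Proposition \ref{prop:higher}).

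\subsection*{Notation and conventions}

All varieties are over $\C$. We shrink $C$ and $C'$ around $0$ without comment, and we identify the special fibre of $\cX'$ with $X_0$. On $C'$ we use an analytic coordinate $s$ with $t=s^N$. We write $\Sigma$ for the reduced singular locus of $X_0$. A Calabi--Yau threefold is a smooth projective threefold $X$ with $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. Our terminology for singularities of pairs is that of \cite{KM98}.

\section{Review of nearby cycles and Du Val singularities}\label{sec:review}

In this section we collect the classical facts that we will use. Suppose that $\cX$ is smooth. Let $\psi$ be the complex of nearby cycles of $\Z_\cX$ on $X_0$, with its monodromy $T$. Its stalk at $p$ computes the cohomology of the Milnor fibre $F_p$. Nearby cycles are unchanged by the base change $t=s^N$, commute with proper direct images and, after a shift, preserve perversity with rational coefficients; see \cite{Dim04}. In particular, if $\pi:\cY\to\cX'$ is a simultaneous resolution with special fibre $Y$, then
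\begin{equation}\label{eq:psi}
\psi\cong R\pi_*\Z_Y,\qquad H^i(F_p,\Z)\cong H^i(\pi^{-1}(p),\Z).
\end{equation}

\begin{theorem}[\cite{ACa73}]\label{thm:acampo}If $p$ is a singular point of $X_0$, then $\sum_i(-1)^i\operatorname{tr}(T\mid H_i(F_p,\Q))=0$.
\end{theorem}

Now let $g(x_1,x_2,x_3)$ be the weighted homogeneous equation of a Du Val singularity, with Coxeter number $h$. Let $M$ be the second homology of its Milnor fibre, a negative definite root lattice. The following can be found in \cite{AGV,Bri68,Slo80}.
\begin{enumerate}
\item[(D1)] The monodromy on $M$ is a Coxeter element. It has trace $-1$ and no non-zero fixed vector. An eigenvector in $M^\vee\otimes\C$ with eigenvalue $e^{\pm2\pi i/h}$ is non-zero on every root \cite[Ch.~V, \S6]{Bou}.
\item[(D2)] Let $f(x,z)$ be a deformation of $g$ with parameters $z$. If every $f(\cdot,z)$ defines a singularity of the same type as $g$ at $x=0$, then $f=g$ after a change of the coordinates $x$ depending on $z$.
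\item[(D3)] Suppose that $h$ divides $N$. For every base of the root system in $M$, the family $\{g=s^N\}$ has a simultaneous resolution whose exceptional curves have that base as their homology classes.
\item[(D4)] Put $\omega=dx_1\wedge dx_2\wedge dx_3/dg$. There is a non-zero linear form $c:M\to\C$ such that, for every holomorphic germ $u$ and every $\delta\in M$,
\[ \int_{\delta_t}u\,\omega=\bigl(u(0)c(\delta)+o(1)\bigr)\,t^{1/h}\qquad(t\to0^+).\]
The form $c$ is an eigenvector as in (D1), so it is non-zero on every root.
\end{enumerate}

Outside a closed subset of codimension at least three, a variety with canonical singularities is analytically a product of a smooth or Du Val surface germ and a smooth germ \cite{Rei80}. If $X_0$ has this form at a singular point, then $t$ is a unit times $g$. The unit can be absorbed, since $g$ is weighted homogeneous. So if $X_0$ is canonical, then $\cX/C$ has Du Val type outside codimension three in $X_0$.

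\section{Three lemmas}

The first lemma says that contracted curves move.

\begin{lemma}\label{lem:move}
Let $\cY$ be a smooth quasi-projective fourfold and $\Gamma\subset\cY$ a projective local complete intersection curve. Suppose that $\chi(\cO_\Gamma)=1$ and that $K_\cY$ is numerically trivial on $\Gamma$. Then the Hilbert scheme of $\cY$ has positive dimension at $[\Gamma]$.
\end{lemma}

\begin{proof}
The normal bundle $\mathcal N$ has rank $3$ and determinant $\omega_\Gamma\otimes\omega_\cY^{-1}$, which has degree $-2\chi(\cO_\Gamma)=-2$. Hence $\chi(\mathcal N)=-2+3=1$. This is a lower bound for the dimension by \cite[\S I.2]{Kol96}.
\end{proof}

The second will be used together with Theorem \ref{thm:acampo}.

\begin{lemma}\label{lem:fold}
Let $M$ be an irreducible root lattice of type $A$, $D$ or $E$, and $T$ a Coxeter element. Let $\sigma\neq1$ be an automorphism of $M$ which preserves a base of the root system and commutes with $T$. Then $T$ has non-zero trace on $M'=(1-\sigma)M_\Q$.
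\end{lemma}

\begin{proof}
We go through the non-trivial diagram automorphisms. If $M=D_r$ with $r\geq4$ and $\sigma$ has order $2$, then $M'$ is a line and the trace is $\pm1$.

If $M=D_4$ and $\sigma$ has order $3$, then $M'$ is a rational plane. The characteristic polynomial of $T$ on $M$ is $(x+1)^2(x^2-x+1)$, so the trace on $M'$ is $-2$ or $1$.

If $M=E_6$, then $M'$ is again a rational plane. The characteristic polynomial is $(x^2+x+1)(x^4-x^2+1)$, so the trace on $M'$ is $-1$.

Finally let $M=A_{m-1}$ with $m\geq3$. Then $T$ is an $m$-cycle and $\sigma=-w$, where $w\in S_m$ is an involution. Since $w$ commutes with $T$ it is a power of $T$, so $m=2k$ and $w=T^k$ with $k\geq2$. Therefore $M'=\ker(T^k-1)$. The eigenvalues of $T$ on this space are the non-trivial $k$th roots of unity, and their sum is $-1$.
\end{proof}

The third concerns flops. The last paragraph of its proof is Koll\'ar's construction \cite{Kol89}, carried out over a base.

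\begin{lemma}\label{lem:flop}
Let $\cY\to C$ be a smooth projective family of threefolds, and let $\varphi:\cY\to\cZ$ be a flopping contraction over $C$, with flop $\cY^+$. Then $\cY^+\to C$ is smooth over a neighbourhood of $0$.
\end{lemma}

\begin{proof}
The variety $\cZ$ is Gorenstein with rational singularities, and $\varphi$ is crepant. Restricting the equality $R\varphi_*\cO_\cY=\cO_\cZ$ to the special fibres, we see that $Z_0$ is normal and that $\varphi_0:Y_0\to Z_0$ is a crepant resolution.

The exceptional locus of $\varphi$ has dimension at most two. So over a punctured neighbourhood of $0$, each $Y_t\to Z_t$ contracts at most finitely many curves, and $R\varphi_*\Q[4]$ is perverse there. Taking nearby cycles shows that $R\varphi_{0*}\Q[3]$ is perverse. A fibre of $\varphi_0$ of dimension $d$ has non-zero cohomology in degree $2d$, so $2d\leq3$. Every crepant divisor over $Z_0$ appears on $Y_0$, and hence none is centred at a point. By \cite[Theorem 5.35]{KM98}, the singularities of $Z_0$ are compound Du Val, and in particular they are hypersurface double points.

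Over a smooth point of $Z_0$ there is nothing to prove. At a singular point, Weierstrass preparation puts $\cZ$ in the form $u^2=G(x_1,x_2,x_3,t)$. The involution $\iota:u\mapsto-u$ preserves $t$. Its quotient is smooth, so $D+\iota^*D$ is locally principal for every Weil divisor $D$. Thus, if $-D$ is relatively ample for $\varphi$, then $D$ is relatively ample for $\iota\circ\varphi$. The flop is therefore $\iota\circ\varphi$, analytically locally on $\cZ$. So $\cY^+$ is locally isomorphic to $\cY$ over $C$.
\end{proof}

\section{From fillings to simultaneous resolutions}

We can now remove the freedom to change the birational model.

\begin{proposition}\label{prop:reduce}
Let $\cX/C$ be a regular minimal degeneration of threefolds which has a birational smooth filling. Then $X_0$ is irreducible with canonical singularities, and $\cX/C$ has a simultaneous resolution.
\end{proposition}

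\begin{proof}
Let $\cY\to C'$ be a filling. After a further base change, we may assume that the smooth compactification $\overline{C'}$ has positive genus. The variety $\cX'$ is normal and Gorenstein, $K_{\cX'}$ is nef over $C'$, and $(\cX',X_0)$ is log canonical by \cite[Proposition 5.20]{KM98}. The pair $(\cY,Y_0)$ is plt.

Choose a common log resolution $a:W\to\cX'$, $b:W\to\cY$, with reduced special fibre $W_0$, and write
\[ K_W+W_0=a^*(K_{\cX'}+X_0)+A=b^*(K_\cY+Y_0)+B. \]
Here $A$ is effective and $a$-exceptional, and $B$ is effective and $b$-exceptional. Both log canonical divisors are nef over $C'$, so the negativity lemma \cite[Lemma 3.39]{KM98} gives $A=B$. The two pairs therefore have the same discrepancies.

For $(\cY,Y_0)$, the only divisor of log discrepancy $0$ is $Y_0$. Hence $X_0$ is irreducible and is the transform of $Y_0$, and $(\cX',X_0)$ is plt. By adjunction $X_0$ is klt, and being Gorenstein it is canonical. Both generic fibres are smooth, so a horizontal divisor has log discrepancy $1$ exactly when it appears on $\cX'$, and also exactly when it appears on $\cY$. Thus $\cX'$ and $\cY$ are isomorphic in codimension one, and $\cX'$ is terminal. Let $\cX''\to\cX'$ be a small projective $\Q$-factorialisation \cite[Corollary 1.4.3]{BCHM}.

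Kawamata \cite{Kaw08} has shown that any birational map between projective $\Q$-factorial terminal varieties with nef canonical divisors is a composition of flops. To apply this, compactify $\cY$ and $\cX''$ over $\overline{C'}$, resolve the singularities in the added fibres, and run the terminal fourfold minimal model program over $\overline{C'}$ (see \cite{BCHM,KMM87}). This changes nothing over $C'$. All rational curves lie in fibres over $\overline{C'}$. So the resulting canonical divisors are nef, by the cone theorem, and all flops take place over $\overline{C'}$.

It follows that $\cY\dashrightarrow\cX''$ is a composition of flops over $C'$, and Lemma \ref{lem:flop} shows that $\cX''\to C'$ is smooth. Away from the special fibre $\cX'$ is smooth, so the small morphism $\cX''\to\cX'$ is an isomorphism there.
\end{proof}

\section{The singularities of the special fibre}

This section contains the main step. Its proof is local on $\cX$, and does not use that $\cX$ is proper over $C$.

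\begin{theorem}\label{thm:local}
Let $\cX\to C$ be a flat morphism from a smooth quasi-projective fourfold, smooth away from $0$, such that $X_0$ has canonical singularities. Let $\pi:\cY\to\cX'$ be a projective morphism which is an isomorphism away from the special fibres, and suppose that $\cY$ is smooth over $C'$. Then $\cX/C$ has Du Val type.
\end{theorem}

Let $Y$ be the special fibre of $\cY$. The fibres of $\pi$ are connected and $Y$ is smooth, so $Y\to X_0$ is birational. Hence $\pi$ is small, and $Y\to X_0$ is a crepant resolution. In particular it is an isomorphism outside $\Sigma$. Fix $p\in\Sigma$ and put $Z=\pi^{-1}(p)_{\mathrm{red}}$. We work over a small Stein neighbourhood of $p$, so that both $Y$ and $\cY$ retract onto $Z$.

The Milnor fibre $F_p$ is Stein of dimension three, so by \eqref{eq:psi} the fibre $Z$ is a curve. Since $R^1\pi_*\cO_Y=0$, every projective curve $\Gamma\subset Y$ supported on $Z$ has $H^1(\cO_\Gamma)=0$. The components $C_1,\ldots,C_\rho$ of $Z$ are therefore smooth rational curves, and any two of them meet in at most one reduced point. Their classes form a basis of $H_2(Z,\Z)$.

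We may assume that $\Sigma\setminus\{p\}$ is a disjoint, possibly empty, union of punctured discs along which $\cX/C$ has Du Val type. Near a point $x$ of such a disc, $Y$ is the product of a minimal resolution and a disc. We call the components of $\pi^{-1}(x)$ \emph{root curves}. They have normal bundle $\cO\oplus\cO(-2)$ in $Y$, and by \eqref{eq:psi} they form a base of the root system in $H_2(F_x,\Z)$. Going around the punctured disc permutes them by a diagram automorphism $\sigma$.

Each $\sigma$-orbit, on each branch of $\Sigma$, sweeps out an irreducible exceptional divisor in $Y$. Call these divisors $E_1,\ldots,E_k$, and let $f_j\in H_2(Z,\Z)$ be the common class of the root curves in $E_j$. Up to rescaling its rows, the matrix $(E_i\cdot f_j)$ is the Gram matrix of the orbit sums in a negative definite lattice. So the classes $f_j$ are linearly independent.

Every small deformation in $\cY$ of a curve supported on $Z$ is again contracted by $\pi$. If it is connected, it is therefore supported either on $Z$, or on $\pi^{-1}(x)$ for a single $x\in\Sigma\setminus\{p\}$.

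\begin{lemma}\label{lem:branch}
We have $k=\rho$ and, after renumbering, $[C_j]=f_j$ for all $j$. The germ $(\Sigma,p)$ is an irreducible curve.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:move}, each $C_i$ deforms to a smooth curve not contained in $Z$, which must be a root curve. So the basis $[C_1],\ldots,[C_\rho]$ is contained in the linearly independent set $f_1,\ldots,f_k$. This proves the first claim, and shows that $\Sigma$ is a curve.

Suppose that $C_i$ meets $C_j$, with $i\neq j$. Then $C_i\cup C_j$ is a nodal curve with $\chi(\cO)=1$. Since $Z$ has only finitely many reduced subcurves, Lemma \ref{lem:move} deforms it to a connected curve in some $\pi^{-1}(x)$ with $x\neq p$. This curve has class $f_i+f_j$, so it contains root curves from both $E_i$ and $E_j$. These two divisors thus lie over the same branch of $\Sigma$. As $Z$ is connected, there is only one branch.
\end{proof}

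Write $M=H_2(F_x,\Z)$ for a point $x\neq p$ of this branch. The next lemma is where the smoothness of $\cX$ at $p$ is essential.

\begin{lemma}\label{lem:sigma}
The automorphism $\sigma$ of $M$ is trivial.
\end{lemma}

\begin{proof}
The monodromy $T$ is an automorphism of the complex $\psi$. So it commutes with $\sigma$, and with the map $M\to H_2(F_p,\Z)$. By Lemma \ref{lem:branch}, this map identifies $H_2(F_p,\Q)$ with $M_\Q/(1-\sigma)M_\Q$. By \eqref{eq:psi}, the homology of $F_p$ lies in degrees $0$ and $2$. Theorem \ref{thm:acampo} therefore says that $T$ has trace $-1$ on $H_2(F_p,\Q)$. By (D1) it also has trace $-1$ on $M_\Q$. Its trace on $(1-\sigma)M_\Q$ is thus zero, and Lemma \ref{lem:fold} gives $\sigma=1$.
\end{proof}

So $E_j$ contains exactly one root curve over each point of $\Sigma\setminus\{p\}$.

\begin{lemma}\label{lem:normal}
Each $C_j$ has normal bundle $\cO\oplus\cO(-2)$ in $Y$.
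\end{lemma}

\begin{proof}
The conormal bundle $\mathcal N^\vee_{C_j/Y}$ has degree $2$. It has no first cohomology, because the first infinitesimal neighbourhood of $C_j$ in $Y$ has $H^1(\cO)=0$. It is not $\cO(1)^{\oplus2}$, because $C_j$ moves in $Y$. It remains to exclude $\cO(-1)\oplus\cO(3)$.

Suppose that this case occurs. The sequence
\[ 0\to\cO\to\mathcal N^\vee_{C_j/\cY}\to\mathcal N^\vee_{C_j/Y}\to0 \]
shows that, up to a scalar, there is exactly one surjection $\mathcal N^\vee_{C_j/\cY}\to\cO(-1)$. It defines a double structure $\Gamma\subset\cY$ on $C_j$. This is a local complete intersection with $h^0(\cO_\Gamma)=1$ and $h^1(\cO_\Gamma)=0$.

Let $\Gamma'$ be a small deformation of $\Gamma$. It is connected and Cohen--Macaulay, has $\chi(\cO_{\Gamma'})=1$, and has class $2f_j$. The components of any one fibre of $\pi$ have the independent classes $f_1,\ldots,f_k$. So the cycle of $\Gamma'$ is $2R$, where $R$ is either $C_j$ or a root curve in $E_j$. Since $\Gamma'$ has no embedded points, $I_R^2\subset I_{\Gamma'}$, and $I_R/I_{\Gamma'}$ is a line bundle on $R$. It has Euler characteristic zero, so it is $\cO(-1)$, and it is a quotient of $\mathcal N^\vee_{R/\cY}$.

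For a root curve, $\mathcal N^\vee_{R/\cY}$ is an extension of $\cO\oplus\cO(2)$ by $\cO$, and has no such quotient. Hence $R=C_j$, and then $\Gamma'=\Gamma$ by uniqueness. So $[\Gamma]$ is an isolated point of the Hilbert scheme, contrary to Lemma \ref{lem:move}.
\end{proof}

The deformation space $H_j$ of $C_j$ in $Y$ has positive dimension and a one-dimensional tangent space, so it is a smooth disc. The map $H_j\to\Sigma$ is bijective, and is therefore the normalisation. The universal $\P^1$-bundle over $H_j$ maps injectively to $Y$. This map is an immersion, because a non-zero section of $\cO\oplus\cO(-2)$ vanishes nowhere. Thus each $E_j$ is smooth, and is a $\P^1$-bundle over the normalisation of $\Sigma$.

\begin{lemma}\label{lem:smooth}
The curve $\Sigma$ is smooth at $p$.
\end{lemma}

\begin{proof}
We use Laufer's computation sequence, with divisors in place of curves. Let $\alpha_j\in M$ be the simple root corresponding to $E_j$. For a positive root $\beta=\sum n_j\alpha_j$ put $D_\beta=\sum n_jE_j$. Then $D_\beta\cdot C_j=\beta\cdot\alpha_j$.

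One can pass from $\alpha_1$ to the highest root $\theta$ by steps $\beta\mapsto\beta+\alpha_j$ with $\beta\cdot\alpha_j=1$. For each step there is an exact sequence
\[ 0\to\cO_Y(-D_{\beta+\alpha_j})\to\cO_Y(-D_\beta)\to\cO_{E_j}(-D_\beta)\to0. \]
The last sheaf has degree $-1$ on the fibres of $E_j\to H_j$, so all its direct images vanish. Hence
\[ R^1\pi_*\cO_Y(-E_1)\cong R^1\pi_*\cO_Y(-D_\theta). \]
The divisor $-D_\theta-K_Y$ is $\pi$-nef, so the right hand side is zero by the analytic form of relative Kawamata--Viehweg vanishing \cite{Nak87}. It follows that
\[ \cO_{X_0}=\pi_*\cO_Y\to\pi_*\cO_{E_1}=\cO_{H_1} \]
is surjective. In other words, the normalisation of $\Sigma$ embeds in $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose coordinates $x_1,x_2,x_3,z$ on $\cX$ at $p$ such that $\Sigma$ is the $z$-axis. On each $E_j$, the function $z\circ\pi$ is the bundle projection. So $z\circ\pi$ is a submersion on $Y$ along $Z$. Its zero set $\widetilde S\subset Y$ is a smooth surface which meets $E_j$ transversally in $C_j$. On this surface we have
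\[ C_i\cdot C_j=E_i\cdot C_j=\alpha_i\cdot\alpha_j. \]
The slice $S=X_0\cap\{z=0\}$ is a hypersurface with an isolated singularity, hence normal, and $\widetilde S\to S$ is a resolution with exceptional curves $C_j$. So $(S,p)$ is the Du Val singularity with root lattice $M$. The nearby slices have the same type, and we conclude by (D2).
\end{proof}

\section{Existence of fillings}

We can now prove the first part of Theorem \ref{thm:intro}. If $\cX/C$ has Du Val type, then $\Sigma$ is a smooth projective curve and the lattices $H_2(F_x,\Z)$ form a local system $\mathbb M$ on it. The monodromy of $\mathbb M$ permutes the roots, so it is finite.

\begin{theorem}\label{thm:minimal}
For a regular minimal degeneration of threefolds $\cX/C$, the following are equivalent.
\begin{enumerate}
\item It has a birational smooth filling.
\item It has a simultaneous resolution.
\item It has Du Val type, and some line bundle on the geometric generic fibre has non-zero degree on every vanishing root.
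\end{enumerate}
\end{theorem}

\begin{proof}
The first two conditions are equivalent by Proposition \ref{prop:reduce}. Suppose that they hold. Then $X_0$ is canonical, and $\cX/C$ has Du Val type by Theorem \ref{thm:local}. A relatively ample line bundle on the simultaneous resolution is positive on the root curves, so it is non-zero on all roots.

Now suppose that (3) holds. Choose $C'$ such that $N$ is divisible by all the Coxeter numbers that occur, and such that the line bundle is given by a divisor on the generic fibre of $\cX'$. Let $D$ be the closure of this divisor in $\cX'$. Since $\cX'$ has canonical singularities, the algebra $\bigoplus_{m\geq0}\cO_{\cX'}(mD)$ is finitely generated \cite{BCHM}. Let $\cY\to\cX'$ be its relative $\operatorname{Proj}$. This is a small projective morphism, and an isomorphism outside $\Sigma$.

Near a point $x\in\Sigma$, the variety $\cX'$ is the product of $\{g=s^N\}$ and a disc. The degree of $D$ is a linear form on $H_2(F_x,\Z)$ which vanishes on no root, so it is positive on a unique base. Let $\cY_x$ be the product of the disc and the simultaneous resolution that (D3) attaches to this base. The strict transform of $D$ on the manifold $\cY_x$ is Cartier. Its degree on a curve can be computed in a nearby fibre, so it is positive on all exceptional curves, and hence relatively ample. Since $\cY_x$ is small over $\cX'$, it coincides with $\cY$ over a neighbourhood of $x$. Therefore $\cY\to C'$ is smooth. Its canonical divisor is the pullback of $K_{\cX'}$, which is nef over $C'$.
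\end{proof}

\begin{corollary}\label{cor:ns}
Suppose in addition that $T$ acts trivially on the N\'eron--Severi group of the geometric generic fibre. Then $\cX/C$ has a birational smooth filling if and only if $X_0$ is smooth.
\end{corollary}

\begin{proof}
If a filling exists, then $\cX/C$ has Du Val type. By (D1), a $T$-invariant class has degree zero on every vanishing root. So condition (3) forces $\Sigma=\emptyset$. The converse is clear.
\end{proof}

\begin{example}\label{ex:product}
Take a Lefschetz pencil of quartic surfaces, near a nodal member, whose geometric generic fibre has Picard number one. Form its product with a fixed curve of positive genus. The result is a regular minimal degeneration of Du Val type. The N\'eron--Severi group of the geometric generic fibre is spanned by the polarisations of the two factors, so by Corollary \ref{cor:ns} there is no projective filling.
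\end{example}

\section{Calabi--Yau threefolds}

For Calabi--Yau threefolds, the condition on line bundles turns out to be automatic.

\begin{theorem}\label{thm:cy}
A regular minimal degeneration of Calabi--Yau threefolds has a birational smooth filling if and only if it has Du Val type. In that case every component of $\Sigma$ is a smooth elliptic curve.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:minimal}, we may suppose that $\cX/C$ has Du Val type, and we must find the line bundle. The fibre $X_0$ is normal and connected, hence integral. Since $K_\cX$ is trivial on the generic fibre, it is trivial near $X_0$.

Let $\Sigma_1$ be a component of $\Sigma$, with normal bundle $\mathcal N$ in $\cX$. Cover it by charts $(x_1,x_2,x_3,z)$ in which $t=g(x)$. In each chart, (D4) gives a section $c$ of $\mathbb M^\vee\otimes\C$. Let $(x',z')$ be a second chart, with section $c'$. For fixed $z$, the map $\phi_z:x\mapsto x'(x,z)$ is an automorphism of $(\C^3,0)$ preserving $g$. It induces the transition map of $\mathbb M$, and $d\phi_z(0)$ is the transition matrix of $\mathcal N$. Since $\phi_z^*\omega=\det(d\phi_z)\,\omega$, property (D4) gives
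\[ c'=\det(d\phi_z(0))\,c. \]
The sections $c$ therefore span a rank one local subsystem $\mathbb L\subset\mathbb M^\vee\otimes\C$, and
\[ \mathbb L\otimes\cO_{\Sigma_1}\cong\det\mathcal N^\vee\cong\omega_{\Sigma_1}^{-1}, \]
where the second isomorphism is adjunction.

A flat line bundle has degree zero, so $\Sigma_1$ is an elliptic curve. Consequently $\mathbb L\otimes\cO_{\Sigma_1}$ is trivial. The monodromy of $\mathbb L$ is finite, hence unitary, and a holomorphically trivial unitary flat line bundle on a compact curve has trivial monodromy. Thus $\mathbb M^\vee\otimes\C$ has a global section on $\Sigma_1$ which is non-zero on every root. The global sections form a vector space defined over $\Q$, and we need only avoid finitely many hyperplanes in it. Doing this on every component, we obtain a class
\[ \lambda\in H^0(\Sigma,\mathbb M^\vee\otimes\Q) \]
which is non-zero on every root.

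The complex of vanishing cycles is $\mathbb M^\vee[-2]$, so there is a $T$-equivariant exact sequence
\[ H^2(X_t,\Q)\to H^0(\Sigma,\mathbb M^\vee\otimes\Q)\to H^3(X_0,\Q). \]
The operator $T-1$ is invertible on the middle term by (D1), and is zero on the last term. Hence the first map is surjective, and $\lambda$ lifts to $H^2(X_t,\Q)$. As $H^2(X_t,\cO_{X_t})=0$, this space is the rational N\'eron--Severi group of the geometric generic fibre. A multiple of the lift is the class of the required line bundle.
\end{proof}

\begin{example}\label{ex:schoen}
Let $S_0\to\P^1$ be the Weierstrass model $y^2=x^3+ax+b$ of a rational elliptic surface with at least one reducible fibre, so that $S_0$ has Du Val points. Define $S_t$ by replacing $b$ with $b+tb'$, where $b'$ is a general form of degree six. Let $S'\to\P^1$ be a smooth rational elliptic surface whose discriminant is disjoint from that of $S_0$. The fibre products $S_t\times_{\P^1}S'$, which are Schoen's Calabi--Yau threefolds \cite{Sch88}, form a regular minimal degeneration of Du Val type. The special fibre is singular along one elliptic curve for each singular point of $S_0$, and a filling exists.
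\end{example}

\section{Higher dimensions}

Theorem \ref{thm:local} also gives information in higher dimensions, by taking slices.

\begin{proposition}\label{prop:higher}
Keep the hypotheses of Theorem \ref{thm:local}, but let $\cX\to C$ have any relative dimension $n\geq3$. Then every component of $\Sigma$ has codimension two in $X_0$, and $\cX/C$ has Du Val type outside a closed subset of codimension at least four in $X_0$.
\end{proposition}

\begin{proof}
Let $p$ be a general point of a component of $\Sigma$ of codimension $c\geq3$. Then $F_p$ is $(c-1)$-connected \cite{KaMa75}, so \eqref{eq:psi} gives $H^2(\pi^{-1}(p),\Q)=0$. Since $\pi$ is projective, this fibre is a point. Then $Y\to X_0$ is an isomorphism near $p$, which is absurd.

Let $\Sigma^\circ\subset\Sigma$ be a dense open subset along which $\cX/C$ has Du Val type, and let $B$ be a component of its complement of dimension $n-3$. On an affine open subset of $\cX$ meeting $B$, choose a morphism to $\mathbb A^{n-3}$ which is dominant on $B$. Take the fibres of $\cX$ and $\cY$ over a general point $a$. By generic smoothness they satisfy the hypotheses of Theorem \ref{thm:local}. Moreover the scheme $\Sigma_a$ is reduced, is the singular locus of $X_{0,a}$, and meets $\Sigma^\circ$ in a dense subset.

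Let $p\in B_a$. By Theorem \ref{thm:local} the curve $\Sigma_a$ is smooth at $p$, and hence so is $\Sigma$. The same theorem shows that a transversal surface slice at $p$ is a Du Val singularity of the same type as at nearby points of $\Sigma^\circ$. By semicontinuity the Milnor number of the slices, and hence their type, is constant along $\Sigma$ near $p$. By (D2), $\cX/C$ has Du Val type at $p$. Such points $p$ fill a dense open subset of $B$.
\end{proof}

The proposition does not settle the filling problem for $n\geq4$. Fibres of $\pi$ of dimension two or more can then occur, and the proof of Lemma \ref{lem:flop} uses relative dimension three.

\end{document}
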